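# The analytic Langlands correspondence for $PGL_2$ on real curves with real ovals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a real curve of genus at least two with real points. We determine the joint spectrum of the Hecke operators on half-densities on the moduli space of real rank two bundles on $X$, taken up to twist. The spectrum is pure point and simple. It consists of all solutions of a boundary value problem for the Liouville equation on $X(\mathbb C)-X(\mathbb R)$, that is, of opers satisfying a gluing condition along the ovals.

*Keywords: Hecke operator, real curve, oper, orbital integral, separation of variables.*

## Introduction

Let $X$ be a smooth projective geometrically connected curve over $\mathbb R$, of genus $g\ge2$, with $X(\mathbb R)\neq\emptyset$. This article describes the spectrum of the Hecke operators on the Hilbert space $\mathcal H$ of half-densities on the moduli space of projective bundles $\mathbb P(E)$, where $E$ is a real vector bundle of rank two on $X$.

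Etingof, Frenkel and Kazhdan defined these operators over every local field [EFK1]. Over $\mathbb C$ they predicted that the spectrum consists of the opers with real monodromy; for genus zero see [EFK2] and [AT]. The problem for real curves was taken up by Gaiotto and Witten [GW, §6] and in [EFK3, §4]. A real $PGL_2$-bundle is either real or quaternionic along each oval of $X(\mathbb R)$, and the spectrum is expected to consist of opers satisfying a boundary condition on the ovals.

We treat the case where all ovals are real. The published results in this case concern $\mathbb P^1$ with marked points, where the spectrum is shown to embed in a set of "balanced" opers ([EFK2, §4.7], [EFK3, Theorem 4.15]). In genus at least two the boundary condition of [EFK3] is conjectural, and we know of no published construction of eigenvectors from opers.

Let $K$ be the canonical bundle and $X'=X(\mathbb C)-X(\mathbb R)$. There is an operator $H_x$ for each $x\in X(\mathbb R)$, and an operator $H_z=H_{\bar z}$ for each $z\in X'$. A *balanced pair* consists of

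- a smooth real section $\varphi$ of $|K|^{-1/2}$ on $X(\mathbb R)$, and
- a conjugation invariant real section $\Phi$ of $|K|^{-1}$ on $X'$, smooth up to the boundary on each side of the ovals,

such that
$$|\partial_z\Phi|^2-\Phi\,\partial_z\partial_{\bar z}\Phi=1\ \text{ on }X',\tag{L}$$
$$\Phi=\varphi^2,\qquad \partial_\nu\Phi=-2\ \text{ on }X(\mathbb R).\tag{B}$$
Here $\partial_\nu$ is the derivative along the normal pointing into $X'$, in any real local coordinate.

**Theorem** (Theorem 5.4.1). *The space $\mathcal H$ is the Hilbert direct sum of lines $\mathcal H_{\varphi,\Phi}$, one for each balanced pair. On this line $H_x$ acts by $\varphi(x)$ and $H_z$ by $\Phi(z)$.*

The method comes from the study by Harinck and Jacquet [HJ] of the pair $(\mathfrak{gl}(4,\mathbb R),\mathfrak{gl}(2,\mathbb R)\times\mathfrak{gl}(2,\mathbb R))$. Their variables are the roots of a real polynomial, which may be real or complex conjugate. In each region the eigenfunctions are sums of products of solutions of second order equations. The passage between regions is controlled by averages, with parameters, over the level sets of a quadratic form of signature $(2,1)$. We apply this scheme to real divisors on $X$.

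Part 1 contains the definitions and attaches an oper to each balanced pair. Part 2 gives the bounds on Hecke operators that we need.

In Part 3 we show that, when two points collide, the matrix coefficients of the Hecke operators are orbital integrals on $\mathfrak{gl}_2$. Condition (B) then follows from the expansion in [HJ, §2.1], and (L) from its complex analogue.

Part 4 separates the variables by a Fourier transform on spaces of extensions. This transform is due to Drinfeld [D]. Its relation to Sklyanin's method was explained by Frenkel [F]; see also [DT]. An eigenvector becomes a product of values of $\varphi$ and $\Phi$, by a symmetry argument which Ambrosino and Teschner [AT] used in genus zero over $\mathbb C$. This gives multiplicity one.

Part 5 proves the converse. The inverse transform of a product depends a priori on a bundle together with a line subbundle. The real line subbundles of a given bundle form many chambers, so differential equations cannot by themselves remove this dependence. Condition (B) is what makes neighbouring chambers agree. Square integrability comes from a determinantal identity.

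Marked points and quaternionic ovals are not treated.

## 1. Preliminaries

### 1.1. Notation

We write $\lambda(F)=\det R\Gamma(X,F)$. Lines depending only on $X$, such as $\lambda(\mathcal O)$, are trivialized once and for all. Only absolute values of isomorphisms between determinant lines are used, so their signs play no role.

Let $\mathrm{Bun}$ be the stack of $PGL_2$-bundles. Its canonical bundle is $\lambda(\mathrm{End}\,E)$. Let $\mathcal B$ be the real manifold of stable bundles $\mathbb P(E)$ without automorphisms, with $E$ real. A half-density assigns to $E$ an element of $|\lambda(\mathrm{End}\,E)|^{1/2}\otimes\mathbb C$, and we extend it by zero where it is not defined. The space $\mathcal H=L^2(\mathcal B)$ is $\mathcal H_0\oplus\mathcal H_1$, according to the parity of $\deg E$.

We denote by $X^{(d)}$ the manifold of real effective divisors of degree $d$. For $D=\sum y_i$ we put $K_D=\bigotimes K_{y_i}$. The components of $\mathrm{Pic}^a(\mathbb R)$ are distinguished by the parities of the degrees on the ovals [GH].

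### 1.2. Balanced pairs and opers

An oper is a holomorphic operator $K^{-1/2}\to K^{3/2}$ which is locally of the form $\partial^2-t$. Two opers differ by a quadratic differential. The monodromy of an oper is irreducible: a flat line subbundle of the jet bundle would have degree zero, so it could neither map nontrivially to $K^{-1/2}$ nor equal the kernel $K^{1/2}$.

**Lemma 1.2.1.** *A balanced pair determines an oper, defined over $\mathbb R$, which annihilates $\varphi$ and $\Phi$. Near a real point let $f_1,f_2$ be real solutions with $f_1f_2'-f_1'f_2=1$, and put $G(z,z')=i\big(f_2(z)f_1(z')-f_1(z)f_2(z')\big)$. Then*
$$\Phi(z)=\varphi(z)\varphi(\bar z)+G(z,\bar z)\qquad(\mathrm{Im}\,z>0).\tag{1}$$

*Proof:* Differentiating (L) gives $\Phi_{zz}\Phi_{\bar z}=\Phi\Phi_{zz\bar z}$. By (L), $\Phi$ and $\Phi_{\bar z}$ have no common zero. Hence $(\Phi_{zz},\Phi_{zz\bar z})=t\,(\Phi,\Phi_{\bar z})$ with $t$ smooth up to the boundary. It follows that $t_{\bar z}\Phi=0$. As $\Phi\ne0$ on a dense set, $t$ is holomorphic.

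Write $z=x+i\theta$, so that $\Phi_{x\theta}=-2\Phi\,\mathrm{Im}\,t$. By (B), $t$ is real at the boundary points where $\varphi\neq0$. On an interval where $\varphi=0$, the $\theta$-derivative of (L) gives $\Phi_{\theta\theta}=0$, and the $\theta$-derivative of the preceding equation gives $\mathrm{Im}\,t=0$. So $t$ extends across the ovals by reflection.

For $\theta>0$ we can write $\Phi=\sum h_{ij}f_i(z)f_j(\bar z)$ with $h$ constant and hermitian, and (L) reads $\det h=-1$. Since $G(z,\bar z)=-2\theta+O(\theta^3)$, condition (B) says that the antisymmetric part of $h$ contributes $G$. The symmetric part then has determinant zero. Its restriction to the real line is $\varphi^2$, so it is $f\otimes f$ for a real solution $f$ with $f^2=\varphi^2$. A nonzero solution has simple zeros and $\varphi$ is smooth, so $\varphi=\pm f$. ∎

For a real effective divisor we put
$$\beta\Big(\sum x_i+\sum(z_j+\bar z_j)\Big)=\prod\varphi(x_i)\prod\Phi(z_j).$$
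This is a continuous section of $|K_D|^{-1/2}$ on $X^{(d)}$.

### 1.3. Hecke operators

For a line $\ell\subset E_x$, let $E_\ell\subset E$ be the sheaf of sections whose value at $x$ lies in $\ell$. The sheaf $\mathcal I=\mathrm{End}\,E\cap\mathrm{End}\,E_\ell$ has colength one in both terms. The quotients are $T=T_\ell\mathbb P(E_x)$ and $T'=T^{-1}\otimes K_x^{-1}$. Hence
$$\lambda(\mathrm{End}\,E_\ell)=\lambda(\mathrm{End}\,E)\otimes T^{-2}\otimes K_x^{-1}.\tag{2}$$
With Lebesgue measure on $\mathbb R$ and $\mathbb C$, this gives a meaning to
$$H_x\psi(E)=\frac1{\sqrt{2\pi}}\int_{\mathbb P(E_x)(\mathbb R)}\psi(E_\ell),\qquad H_z\psi(E)=\frac1\pi\int_{\mathbb P(E_z)}\psi(E_\ell\cap E_{\bar\ell}).$$
On nonnegative half-densities these operators commute, by Tonelli's theorem. They are symmetric, because the canonical bundle of the space of pairs $(E,\ell)$ is $\lambda(\mathcal I)$, in which $E$ and $E_\ell$ play the same role. For a real effective divisor $D$, let $H_D$ be the product of the operators at its closed points.

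Composing (2) for two modifications $E\supset E'\supset E''$ at $x$ and $y$ gives an isomorphism $\varkappa$, which involves the square of the canonical bundle of the surface of such chains. Since $|d\alpha\wedge d\bar\alpha|$ is twice Lebesgue measure, every $H_D$ with $D\in X^{(2)}$ is $1/2\pi$ times the integral of $\psi(E'')|\varkappa|^{1/2}$ over a real surface.

Trivialize $E$ over a disc with coordinate $z$. Let $Y$ be the complex manifold of subsheaves $E''$ of colength two with quotient supported in the disc. Let $Y_D$ be its fibre over a divisor $D$. The manifold $Y$ is covered by charts of two kinds.

(a) $E''=(z-A)\mathcal O^2$, with $A=x+\begin{pmatrix}a&b\\c&-a\end{pmatrix}$. Here $D=\{x\pm\sqrt\tau\}$ with $\tau=a^2+bc$, and we put $\omega_Y=da\,db\,dc/d\tau$. The points where $A$ is scalar are called *vertices*.

(b) $E''=\begin{pmatrix}p(z)&b_0+b_1z\\0&1\end{pmatrix}\mathcal O^2$ in some basis, where $p$ is the monic equation of $D$. Here we put $\omega_Y=db_0\,db_1$.

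**Lemma 1.3.1.** *In each chart, $|\varkappa|$ is $|\omega_Y|^2$ times a positive real analytic function. At a vertex this function equals $1$, under the identification $\mathrm{End}\,E(-x)=\mathrm{End}\,E$.*

*Proof:* On the manifold of chains, $\omega_Y$ pulls back to a nowhere vanishing relative $2$-form. For (b) this is immediate. For (a), the chain given by
$$\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}\begin{pmatrix}z-x&0\\0&1\end{pmatrix}\cdot\begin{pmatrix}1&0\\ \alpha'&z-y\end{pmatrix}$$
has $\omega_Y=\pm d\alpha\,d\alpha'$. Thus $\varkappa=k\,\omega_Y^2$ with $k$ holomorphic and invertible.

For $x\ne y$, exchanging the two modifications preserves $k^2$. So $k^2$ descends to the chart outside the discriminant. By properness and Riemann's theorem it extends to an invertible holomorphic function.

When $x=y$ and $\alpha'=0$, the second modification undoes the first up to twist, and $\partial_\alpha\otimes\partial_{\alpha'}\in T\otimes T'=K_x^{-1}$ is dual to $dz$. Hence $|k|=1$ there. ∎

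## 2. Bounds for the Hecke operators

### 2.1. A positive half-density

Stable projective bundles of odd degree form a compact complex orbifold. A hermitian metric on its canonical bundle gives a positive half-density $\rho$ on the compact space $\mathcal N$ of stable real $\mathbb P(E)$ of odd degree.

**Lemma 2.1.1.** *We have $H_D\rho\le C\rho$, uniformly for $D\in X^{(2)}$. The operator $H_x^2$ preserves continuous half-densities on $\mathcal N$.*

*Proof:* The real pairs $(E,E'')$, with $E$ stable of degree one and $E''$ of colength two, form a compact space, so we may work locally. Where $E''$ is stable the integrand is bounded.

Suppose that $E''$ is unstable. Then $E''=L+E(-D)$ for a line subbundle $L\subset E$ of degree zero. Put $Q=E/L$ and $M=L^{-1}Q$, both of degree one.

*There are finitely many such $L$* (compare [LN]). Any other one is isomorphic to $Q(-y)$, where the extension class of $E$ is proportional to evaluation at $y$ on $H^0(KM)$. This space has dimension $g\geq2$, so there are finitely many $y$. Moreover $\mathrm{Hom}(Q(-y),E)$ has dimension at most one. Otherwise some nonzero map would vanish at a point, contradicting stability.

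*The size of $\rho$.* Consider the family $\bar\partial+\begin{pmatrix}a_1&\eta\\ \xi&a_2\end{pmatrix}$ on $L\oplus Q(-D)$, with harmonic entries. It is versal near the origin, and it contains $E''$ at a point $a=\xi=0$ with $\eta$ as small as we like. So we may regard $\xi$ as a holomorphic function of nearby pairs.

The group $\mathbb C^*$ acts by $(\eta,\xi)\mapsto(t^{-1}\eta,t\xi)$. It acts with weight $\pm2$ on the determinant line at the origin. Averaging over the circle gives an eigensection which is a frame near the origin. Rescale $\xi\neq0$ to a fixed small norm. This brings us near a compact set of nonsplit extensions of $L$ by $Q(-D)$, which are stable. Therefore $\rho\le C|\xi|^{-1}$.

*The zeros of $\xi$.* On the fibre over $(E,D)$ they are isolated, by the finiteness above. The tangent space to this fibre is $H^0(M|_D)$, of dimension two. If $d\xi$ kills a tangent vector, then $L$ deforms to first order with $E''$, so the vector comes from $H^0(M)$. As $h^0(M)\le1$, the restriction of $d\xi$ to the fibre is nonzero.

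Choose real coordinates $(u,v)$ on the fibres, with $u$ a real linear function of $\xi$. Weierstrass preparation on $u=0$ gives $|\xi|\ge c(|u|+|P(v)|)$. Here $P$ is a monic polynomial of fixed degree, with bounded coefficients depending on $(E,D)$. For small $\delta>0$,
$$\int|\xi|^{-1-\delta}\,du\,dv\le C\int|P(v)|^{-\delta}\,dv\le C'.$$
This proves the bound. It also gives uniform integrability, and hence the continuity. ∎

### 2.2. Boundedness and a first eigenvector

**Proposition 2.2.1.** *The $H_D$ are commuting bounded self-adjoint operators, uniformly bounded in each degree. The operators $H_x$ are compact. In particular there is a nonzero joint eigenvector.*

*Proof:* The half-density $\rho'=\rho+H_x\rho$ is positive and finite almost everywhere. By Lemma 2.1.1 and commutativity, $H_x\rho'\le C\rho'$ and $H_D\rho'\le C\rho'$ for $D\in X^{(2)}$. Schur's test gives the first assertion.

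Two stable bundles with the same determinant are isomorphic on $X-x$. So each is, up to twist, the end of a chain of $2k$ modifications of the other at $x$, for some $k$. Call a chain $E=E_0\supset\dots\supset E_{2k}$, with $\deg E$ odd, *good* if its terms of odd degree are stable and the map to $E_{2k}$ is submersive with $E$ fixed.

By Baire's theorem and generic smoothness, every complex stable $E$ of odd degree has good chains of some length. The set of $E$ having good chains of length $2k$ is Zariski open and increases with $k$. So one $k$ works for all $E$. For real $E$, almost every real chain of this length is then good.

Let $T=H_x^{2k}$ on $\mathcal H_1$. Insert in its defining integral continuous cutoffs $\chi_j$ with compact support in the good set, increasing to $1$ there. The resulting operators $T_j$ have bounded kernels on $\mathcal N\times\mathcal N$, so they are compact. By Dini's theorem $(T-T_j)\rho\le\varepsilon_j\rho$ with $\varepsilon_j\to0$. The transpose of $T-T_j$ is dominated by $T$, so Schur's test gives $\|T-T_j\|\to0$.

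Thus $T$ is compact. So is $H_x$, which is self-adjoint and exchanges $\mathcal H_0$ and $\mathcal H_1$. It has a nonzero eigenvalue, whose finite dimensional eigenspace contains a joint eigenvector. ∎

## 3. Behaviour of the matrix coefficients

### 3.1. Averages over quadrics

Let $F\in C_c^\infty(\mathfrak{gl}_2(\mathbb R))$ or $C_c^\infty(\mathfrak{gl}_2(\mathbb C))$. In the notation of chart (a), let $\mathcal MF(x,\tau)$ be its integral over $Y_D$, against $|\omega_Y|/2\pi$ or $|\omega_Y|^2/\pi^2$ respectively.

**Lemma 3.1.1.**

1. *In the real case, $\mathcal MF=F_0(x,\tau)+(-\tau)_+^{1/2}F_1(x,\tau)$ with $F_0,F_1$ smooth and $F_1(x,0)=-2F(x\cdot1)$.*
2. *In the complex case, $\mathcal MF(x,t^2)$ is smooth in $(x,t)$, and $\partial_t\partial_{\bar t}\,\mathcal MF(x,t^2)|_{t=0}=-2F(x\cdot1)$.*

*Proof:* For the form $a^2+y^2-w^2$ with Lebesgue measure, and with smooth parameters, [HJ, §2.1] gives such an expansion with leading singular coefficient $-2\pi F(0)$. The substitution $b=y+w$, $c=y-w$ has Jacobian $2$. This proves 1.

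Assertion 2 is the limit formula of Gelfand–Naimark and Harish-Chandra. We check its constant. The coordinates $(\alpha,\alpha')$ give
$$\mathcal MF(x,t^2)=\frac1\pi\int_{\mathbb C}F^\natural\begin{pmatrix}x+t&w\\0&x-t\end{pmatrix}d^2w,$$
where $F^\natural$ is the average of $F$ under $SU(2)$. This is smooth. If $F$ vanishes near the vertex, it is a smooth function of $t^2$, so the derivative in question is zero. For $x=0$ that derivative is therefore a distribution supported at the origin. It is invariant under $F\mapsto F(r\,\cdot)$, so it is a multiple of $F(0)$. The function $F=e^{-\pi\|A\|^2}$ gives $\pi^{-1}e^{-2\pi|t|^2}$, whence the constant. ∎

### 3.2. Descent

**Proposition 3.2.1.** *Let $f$ be a smooth compactly supported half-density on $\mathcal B$.*

1. *The $\mathcal H$-valued function $H_xf$ is smooth on $X(\mathbb R)$, and $H_zf$ is smooth on $X'$ up to the boundary. On the boundary, $H_zf=H_x^2f$ and $\partial_\nu H_zf=-2f$.*
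2. *The function $H_{z+t}H_{z-t}f$ is smooth near $t=0$, and $\partial_t\partial_{\bar t}H_{z+t}H_{z-t}f|_{t=0}=-2f$.*

*Proof:* Let $\mathcal Z$ be the manifold of real pairs $(E,E'')$, where $E\in\mathcal B$ and $E''$ has colength two, with divisor $D$ near a given real point. For $\psi\in\mathcal H$, the number $\langle H_D\psi,f\rangle$ is the fibre integral, for $\mathcal Z\to X^{(2)}$, of $\psi(E'')$ times a smooth density. After a cutoff in $D$ this density has compact support.

Given a point of $\mathcal Z$, choose a real versal family $S$ containing $E''$, trivialized over the disc. The sheaf $E(-D)$ has colength two in $E''$, with divisor $D$. So an open subset of $S\times Y(\mathbb R)$ maps submersively onto a neighbourhood of the point, respecting $D$ and the vertices.

Integration along the fibres of a surjective submersion is surjective on test densities. With a partition of unity, $\langle H_D\psi,f\rangle$ is therefore a finite sum of terms
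$$\int_{Y_D(\mathbb R)}F\,|\omega_Y|,\qquad F(y)=\int_S\alpha(s,y)\psi(s)\,ds,$$
with $\alpha$ smooth and compactly supported, and $y$ in one chart. Push forward a nonnegative function in place of $\alpha$, and use the boundedness of $H_D$ on $|\psi|$. This shows that the $L^1$ norm of $\psi$ on the relevant part of $S$ is at most $C\|\psi\|$. Hence $F$ is a test function depending continuously on $\psi$.

A chart (b) contributes a smooth function of $D$. A chart (a) contributes an average $\mathcal MF$. For $z=x+i\theta$ we have $\tau=-\theta^2$, so Lemma 3.1.1 gives weak smoothness up to the boundary. Weak smoothness implies smoothness. The boundary value is $H_{2x}f=H_x^2f$.

To find the normal derivative we may take $\psi$ smooth and compactly supported. The part of the integral away from the vertices is smooth in $D$ and contributes nothing. To the part near the vertices we apply Lemmas 1.3.1 and 3.1.1, with $E$ as a parameter. The result is $-2\langle\psi,f\rangle$.

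The same argument with one modification, where there is no vertex, gives the smoothness of $H_xf$, and that of $H_zf$ in the interior. With $Y(\mathbb C)$ in place of $Y(\mathbb R)$, over a disc in $X'$, it gives 2. ∎

**Corollary 3.2.2.** *The eigenvalue of any joint eigenvector is a balanced pair. More generally, identify $\mathcal H$ with $L^2(\Xi,\mu)$ so that all Hecke operators are multiplications. Then $H_x$ and $H_z$ multiply by $\varphi_\xi(x)$ and $\Phi_\xi(z)$, where $(\varphi_\xi,\Phi_\xi)$ is balanced for almost every $\xi$.*

*Proof:* Take a countable dense set of vectors $f$ as above. By Fubini's theorem and Sobolev's lemma, $(H_xf)(\xi)$ and $(H_zf)(\xi)$ have versions which are smooth in $x$ and $z$ for almost every $\xi$. Dividing by $f(\xi)$, where it is nonzero, defines $\varphi_\xi$ and $\Phi_\xi$.

Outside a null set the identities of Proposition 3.2.1 hold at a countable dense set of points, and hence everywhere. The first two give (B). The last gives (L), because
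$$\partial_t\partial_{\bar t}\,\Phi(z+t)\Phi(z-t)|_{t=0}=2\Phi\Phi_{z\bar z}-2|\Phi_z|^2.\qquad∎$$

## 4. Separation of variables and differential operators

### 4.1. Spaces of extensions

For a real line bundle $M$ of degree $m\geq g-1$, put $V_M=H^0(KM)$. Its dimension is $n=m+g-1$, and its nonzero elements have $d=m+2g-2$ zeros. A point $e\in V_M^*=H^1(M^{-1})$ defines an extension
$$0\to\mathcal O\to E_e\to M\to0.$$
These spaces form vector bundles $\mathcal V_m$ and $\mathcal V_m^*$ over $\mathrm{Pic}^m(\mathbb R)$. The quotient of $\mathcal V_m^*$ by scaling classifies, up to twist, the pairs $(E,L)$ with $L\subset E$ a line subbundle of *level* $m=\deg\mathrm{Hom}(L,E/L)$.

Since $\lambda(\mathrm{End}\,E_e)=\lambda(M)\lambda(M^{-1})$, a half-density $\psi$ pulls back to a function $\psi_m(M,e)$, with values in a line depending only on $M$. On vector spaces we use Lebesgue measure divided by $\sqrt{2\pi}$ in each coordinate, and the Fourier kernel $e^{i\langle e,s\rangle}$. We put $m_0=4g+2$.

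**Lemma 4.1.1.** *Let $\psi\in\mathcal H$.*

1. *The function $(H_D\psi)_m(M,\cdot)$ is the integral of $\psi_{m+\deg D}(M(D),\cdot)$ along the fibres of $r_D:V_{M(D)}^*\to V_M^*$.*
2. *For $m\ge m_0$, the function $\psi_m$ is even and homogeneous of degree $-m$. It is locally integrable, with local $L^1$ norms at most $C\|\psi\|$.*

*Proof:* The lines $\ell\ne\mathcal O_x$ in $(E_e)_x$ form an affine line with direction $M_x^{-1}=\ker r_x$. The bundles $(E_e)_\ell(x)$ are the extensions in $r_x^{-1}(e)$. The sheaves $\mathrm{End}\,E$, $\mathcal I$ and $\mathrm{End}\,E_\ell$ are compatibly filtered, so (2) is the isomorphism given by their graded pieces. This proves 1 for one point, and the general case follows by composition.

For $m=g-1$ and $H^0(M)=0$, the map $(E,L)\mapsto E$ is étale, with fibres of bounded cardinality over $\mathcal B$. So $\psi_{g-1}$ represents a locally square integrable half-density on $\mathbb P(\mathcal V_{g-1}^*)$ over this set of $M$. In particular its degree is $-n/2=-(g-1)$.

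For $m\ge m_0$ we can choose, locally in $M$, a divisor $D$ of degree $m-g+1$ with $H^0(M(-D))=0$. Applying 1 to $|\psi|$ gives the bound in 2. The degree of homogeneity is the weight of scaling on the determinant line, and by 1 it drops by one at each level. ∎

### 4.2. Products

The fibrewise Fourier transform $\hat\psi_m$ has degree $-(g-1)$, and takes values in $|\lambda(M)/\lambda(KM)|^{1/2}$. Let $s\in V_M$ have divisor $D$. The inclusions $K^{-1}\to M$ and $\mathcal O\to KM$ given by $s$ identify this line with $|K_D|^{-1/2}$. Away from the zero section, $\hat\psi_m$ is thus a generalized section $u_d$ of $|K_D|^{-1/2}$ on $X^{(d)}$.

In the same way the section $\beta$ attached to a balanced pair gives a function $W_m$ on $\mathcal V_m$. It is continuous off the zero section and homogeneous of degree $-(g-1)$. Let $\omega$ be a real holomorphic $1$-form with simple zeros $p_\alpha$ outside $D=\sum y_i$. Then, up to a positive constant,
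$$W_m(s)=\beta(D)\prod_i|\omega(y_i)|^{1/2}\prod_\alpha|s(p_\alpha)|^{-1/2}.\tag{3}$$
By Lemma 1.2.1, near a reduced divisor $W_m$ is the restriction to real points of a sum of holomorphic functions
$$\prod_i f_i(y_i)\,\omega(y_i)^{1/2}\prod_\alpha s(p_\alpha)^{-1/2},\tag{4}$$
where the $f_i$ are local solutions of the oper. We call these *products of solutions*.

**Proposition 4.2.1.** *Let $\psi$ be a joint eigenvector with eigenvalue $(\varphi,\Phi)$. There is a constant $c$ such that $u_d=c\beta$ on reduced divisors, for all $m\ge m_0$. If $c=0$, then $\psi=0$. So the joint eigenspaces have dimension at most one.*

*Proof:* Truncate $\psi_{m+k}$ to $|e|\le j$, where $k=1$ or $2$. The Fourier transforms of the truncations are continuous in $s$ and converge to $\hat\psi_{m+k}$. Pull them back by the addition map
$$\iota:X^{(k)}\times X^{(d)}\to X^{(d+k)},$$
lifted to the spaces of nonzero sections. Restriction to a subspace is dual to integration along fibres. Lemma 4.1.1 and dominated convergence, with majorant $(H_D|\psi|)_m$, therefore show that the pullbacks converge as distributions to $\beta(D)u_d(D')$.

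On reduced divisors $\iota$ is a local diffeomorphism, so $u_{d+k}(D+D')=\beta(D)u_d(D')$ there. Iterating gives
$$\beta(D)u_{d'}(D')=\beta(D')u_d(D)$$
for disjoint reduced $D,D'$ of levels at least $m_0$. Every divisor is disjoint from a reduced divisor of large degree at which $\beta\ne0$. Hence $u_d=c\beta$ on reduced divisors, with a single constant $c$.

Suppose that $c=0$. We show that $u_d$ vanishes near any $D_0$, by induction on the sum of the multiplicities of the multiple points of $D_0$. Choose $z\in X'$ outside $D_0$ with $\Phi(z)\neq0$. It suffices to show that $u_{d+2}$ vanishes near $D_0+z+\bar z$.

Let $k\geq2$ be the multiplicity of a point of $D_0$. Consider the local branch of $\iota$ which splits off a divisor of degree two at this point.

- At a nonreal point it is the multiplication map $\mathbb C\times\mathbb C^{k-1}\to\mathbb C^k$ of monic polynomials, which has degree $k$.
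- At a real point it is the multiplication map $\mathbb R^2\times\mathbb R^{k-2}\to\mathbb R^k$. Its Jacobian is the resultant. Its degree is $\lfloor k/2\rfloor$, as one sees at a polynomial with at most one real root.

In both cases the map is proper of nonzero degree. Oriented pushforward after pullback is multiplication by this degree. So $u_{d+2}$ is locally a multiple of the pushforward of $\beta(D)u_d(D')$, which vanishes by induction.

Thus $\hat\psi_m$ is supported on the zero section. Its degree is $-(g-1)>-n$, so it vanishes. Every real stable bundle has real line subbundles of all large levels of the right parity, and the maps $(E,L)\mapsto E$ are submersions. Hence $\psi=0$. ∎

### 4.3. Vertical vector fields

Let $m\ge m_0$. Work algebraically over an affine open subset of $\mathrm{Pic}^m$ defined over $\mathbb R$, on which all the bundles involved are trivial.

The morphism $\mathcal V_m^*\to\mathrm{Bun}$ is smooth, since $H^1(M)=0$. Its relative tangent bundle is an extension of $H^0(M)$ by the line spanned by the Euler field. The isomorphism $E_e\simeq E_{te}$ acts on $H^0(M)$ by $t^{-1}$. As the space is affine, the extension splits equivariantly.

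So each real section of the bundle $H^0(M)$ gives a vertical vector field, homogeneous of degree one in $e$. It acts on pulled back half-densities by an operator
$$P=(\text{linear in }e)\,\partial_M+(\text{quadratic in }e)\,\partial_e+(\text{linear in }e).$$
The flow preserves the isomorphism class of $E_e$, so it preserves the locally integrable function $\psi_m$. Hence $P\psi_m=0$ for every $\psi\in\mathcal H$. The Fourier transform $\hat P$ is an algebraic differential operator on $\mathcal V_m$, of order at most two and homogeneous of degree $-1$.

**Proposition 4.3.1.** *For every oper, $\hat P$ annihilates all products of solutions.*

*Proof:* Take a nonzero joint eigenvector (Proposition 2.2.1), and let $\partial^2-t_0$ be its oper. By Proposition 4.2.1, $\hat P$ annihilates a nonzero sum of products of solutions of this oper.

The tensors annihilated by $\hat P$ form a subspace which is stable under analytic continuation. The fundamental group of a nonempty Zariski open subset of $X^d$ surjects onto $\pi_1(X)^d$, and the latter acts irreducibly on the $d$-th tensor power of the space of solutions. So $\hat P$ annihilates all products of solutions of $\partial^2-t_0$.

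Regard $\hat P$, through (4), as acting on functions of $y_1,\dots,y_d$. Write it as
$$\sum_jc_j\,\big(\partial_j^2-t_0(y_j)\big)+R,$$
where $R$ has order at most one in each variable. The value and derivative of each $f_j$ at a point are arbitrary, so $R=0$.

It remains to show that $\sum_jc_jq(y_j)=0$ for every quadratic differential $q$. Near any divisor, reduced or not, choose local coordinates and a local primitive $\tilde q$ of $q$. The symmetric functions $\sum\tilde q(y_j)$ and $\sum y_j$ are holomorphic in $(M,s)$. The polarized second order symbol of $\hat P$, evaluated on their differentials, is $\sum c_jq(y_j)$. So this function is holomorphic on the complexification of $V_M$ minus the origin. It has degree $-1$, and therefore vanishes by Hartogs' theorem. ∎

## 5. Gluing conditions and eigenvectors

Fix a balanced pair. For even $m\ge m_0$, let $\Psi_m$ be the inverse Fourier transform of $W_m$. It is a distribution on $\mathcal V_m^*$, homogeneous of degree $-m$. We shall show that it is the pullback of a vector of $\mathcal H_0$.

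### 5.1. Gluing along the discriminant

Let $\varpi:\tilde Z\to Z$ be a finite surjective map of complex manifolds with real structures. Assume that its ramification is generically simple, that $\tilde Z(\mathbb R)$ is oriented, and that $Z$ has real coordinates $\zeta_k$. Let $J$ be the Jacobian.

Call a meromorphic function $F$ on $\tilde Z$ *admissible* if $JF$ is holomorphic. The pushforward of the form $F\varpi^*d\zeta$ is then the locally integrable function
$$\varpi_*F(\zeta)=\sum_{y\in\tilde Z(\mathbb R),\ \varpi(y)=\zeta}\mathrm{sgn}\,J(y)\,F(y).$$

**Lemma 5.1.1.** *If the $F_k$ and $F_0=\sum_k\partial F_k/\partial\zeta_k$ are admissible, then $\sum_k\partial_k\varpi_*F_k=\varpi_*F_0$ as distributions.*

*Proof:* The form $\gamma=\sum F_k\,\varpi^*(\iota_{\partial_k}d\zeta)$ satisfies $d\gamma=F_0\,\varpi^*d\zeta$. At a general ramification point choose coordinates with $\varpi(t,w)=(t^2,w)$. Then $\gamma$ is $a(w)\,dw/t$ plus a holomorphic form, where $dw$ is the product of the $dw_i$. As $d\gamma$ is holomorphic, $a=0$. So $\gamma$ is holomorphic outside codimension two, and hence everywhere. Apply Stokes' theorem to $(h\circ\varpi)\gamma$, for a test function $h$. ∎

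Near a given divisor, $\beta$ is a product of factors, one for each closed point. At a real point of multiplicity $k$, nearby divisors are monic real polynomials of degree $k$. For $2l\le k$, consider the map
$$\varpi_l:(z_1,z_1',\dots,z_l,z_l',r)\mapsto r\prod_iq_i,\qquad q_i=(z-z_i)(z-z_i'),$$
where $r$ is monic of degree $k-2l$. The real points of the source are given by $z_i'=\bar z_i$ and $r$ real. On them the Jacobian is a constant times
$$\prod_i\mathrm{Im}\,z_i\cdot\mathcal R,\qquad \mathcal R=\prod_{i<j}|q_j(z_i)|^2\prod_i|r(z_i)|^2\ \geq 0.$$
Since $G$ is antisymmetric, expanding (1) shows that the local factor of $\beta$ is
$$\sum_l\frac1{2^l\,l!}\,\varpi_{l*}\Big(\prod_iG(z_i,z_i')\prod_{r(y)=0}\varphi(y)\Big).\tag{5}$$
At a nonreal point of multiplicity $k$, the local factor is $1/k!$ times the pushforward of $\prod\Phi(z_i)$ from ordered roots.

Thus, locally off the zero section, *$W_m$ is a finite sum of functions $\varpi_*F$, where each $F$ is holomorphic and is a sum of products of solutions.*

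**Proposition 5.1.2.** *We have $P\Psi_m=0$ for all the operators $P$ of §4.3.*

*Proof:* Write $\hat P=\sum\partial_k\,a_{kl}\,\partial_l+\sum b_l\partial_l+c$. For $F$ as above, the functions $\partial_lF$ are admissible. By Proposition 4.3.1, so is $\sum\partial_k(a_{kl}\partial_lF)$. Two applications of Lemma 5.1.1 give $\hat P\varpi_*F=0$. So $\hat PW_m$ is supported on the zero section. Its degree is $-g>-n$, and it vanishes. ∎

Consequently, near a pair $(E,L)$ with $E\in\mathcal B$, the distribution $\Psi_m$ is the pullback of a unique germ $\gamma(E,L)$ of generalized half-density at $E$. This germ is locally constant in $L$.

### 5.2. Gluing across the walls

Fix $x\in X(\mathbb R)$, a real coordinate centred at $x$, and a local frame of $M$. Consider $V_{M(2x)}\supset V_{M(x)}\supset V_M$. Write the elements of the first space as $(s_1,\eta)$, with $s_1\in V_{M(x)}$ and $\eta=s(x)$. Write the dual coordinates as $(e_1,w)$, and let $e\in V_M^*$ be the image of $e_1$.

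**Lemma 5.2.1.** *As $R\to+\infty$, the distributions $R^2\Psi_{m+2}(M(2x),e_1,Rw)$ converge on $w\neq0$ to $w^{-2}\Psi_m(M,e)$.*

*Proof:* Let $h(M,s_1)$ be a Schwartz function with small support in $M$. Put $I(\eta)=\int hW_{m+2}\,dM\,ds_1$, a bounded continuous function. We claim that
$$I(\eta)=I(0)+c\,\eta-\sqrt{\pi/2}\;|\eta|\int_{\mathcal V_m}hW_m+O(|\eta|^{3/2}).\tag{6}$$
Granting this, apply the inverse Fourier transform to $R\,I(\eta/R)$. The first two terms give distributions supported at $w=0$, and the remainder tends to zero. The function $-\sqrt{\pi/2}\,|\eta|$ gives $w^{-2}$. The lemma follows.

To prove (6), multiply $h$ by a cutoff in $\eta$ and consider the Mellin transforms
$$Z_\epsilon(\mu)=\int|\eta|^\mu\,\mathrm{sgn}(\eta)^\epsilon\,hW_{m+2},\qquad\epsilon=0,1.$$
Integrate first along the lines through the origin of $V_{M(2x)}$. This replaces $h$ by a smooth function of the divisor, holomorphic for $\mathrm{Re}\,\mu>-3$. It decreases rapidly on vertical strips, together with its derivatives.

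Next use a partition of unity and the decomposition of §5.1, with (5) at $x$. In each term, $\eta$ is a unit times $\prod|z_i|^2\cdot r(0)$, and the density is a smooth multiple of $\mathcal R\prod(\mathrm{Im}\,z_i)^2$. The $z_i$ and, if $\deg r>0$, the number $r(0)$ are independent coordinates. In $\mathrm{Re}\,\mu>-3$ they give the following simple poles.

- The variable $r(0)$ gives a pole at $-1$ for $\epsilon=0$, and at $-2$ for $\epsilon=1$.
- Each $z_i$ gives a pole at $-2$, whose residue is a multiple of restriction to $z_i=0$.

At $z_i=0$ the polynomial $\mathcal R$ is divisible by $r(0)^2\prod_{j\ne i}|z_j|^4$. This cancels the singularities in all the other variables at $\mu=-2$. So the poles of $Z_\epsilon$ are simple, and Mellin inversion gives
$$I(\eta)=I(0)+c\eta+c'|\eta|+O(|\eta|^{3/2}).$$
The same cancellation shows that $c'$ is the integral of $h$ against an absolutely continuous measure on $\mathcal V_m$.

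We may therefore compute this measure near a section whose zero at $x$ is exactly double. Write $s=(z^2+az+b)v(z)$ with $v(0)\ne0$. By (B), the leading singular term of $W_{m+2}$ is $-2(b-a^2/4)_+^{1/2}W_m$. To leading order, $s'(0)=av(0)$ and $\eta=bv(0)$. Since $\int(b-a^2/4)_+^{1/2}da=\pi b_+$, integration in $s'(0)$ gives
$$-\frac{2\pi}{\sqrt{2\pi}}\,|v(0)|\Big(\frac\eta{v(0)}\Big)_+W_m=-\sqrt{\pi/2}\,\big(|\eta|\pm\eta\big)W_m.$$
This proves (6). ∎

**Proposition 5.2.2.** *The germ $\gamma(E,L)$ is independent of $L$ and of its level. So there is a generalized half-density $\psi$ on the even part of $\mathcal B$ such that $\Psi_m=\psi_m$ over $\mathcal B$, for all even $m\ge m_0$.*

*Proof:* Let $\mathcal Q_m(E)$ be the space of nonzero real maps $L\to E$, up to scalars, with $\deg(L^{-1}E)=m$. For $m\geq m_0$ we have $H^1(L^{-1}E(-D))=0$ whenever $\deg D\le2$. So $\mathcal Q_m(E)$ is a bundle of real projective spaces over the real points of a Picard variety.

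The maps with exactly one simple zero, which is then real, form a smooth hypersurface, the *wall*. The other maps with zeros lie in a subset of codimension at least two. All this holds in families over $\mathcal B$.

Let $L\subset E$ be a subbundle of level $m$. Then $L(-x)\to E$ lies on the wall of $\mathcal Q_{m+2}(E)$. On the two sides of the wall near this point, $\Psi_{m+2}$ is the pullback of germs $\gamma_+$ and $\gamma_-$. We show that both equal $\gamma(E,L)$.

For fixed $e_1$, the $w$-line is the affine part of the Hecke line of $E_{e_1}$ (Lemma 4.1.1). Its point at infinity is $\ell=\mathcal O_x$, and the corresponding modification is $E_e$. Let $\varepsilon\sim1/w$ be the coordinate at that point. In a local basis the map $\mathcal O(-x)\to(E_{e_1})_\ell$ is $(z,-\varepsilon)$, so this family crosses the wall transversally at $\varepsilon=0$.

The map to $\mathcal B$ is already submersive on $\varepsilon=0$. Hence the pullbacks of $\gamma_\pm$ are smooth functions of $\varepsilon$ with values in distributions. Now $\Psi_{m+2}|dw|$ is the Hecke integrand, and $|d\varepsilon|\sim w^{-2}|dw|$. At $\varepsilon=0$ the isomorphism (2) is again given by the graded pieces, so the limiting frame is that of level $m$.

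It follows that $w^2\Psi_{m+2}$ tends to $(\gamma_\pm)_m$ at the two ends of the line. By Lemma 5.2.1, $\gamma_+=\gamma_-=\gamma(E,L)$.

Thus $\gamma(E,\cdot)$ is constant on the subbundles in each component of $\mathcal Q_{m+2}(E)$. It is also unchanged when $L$ is replaced by a subbundle close to $L(-x)$. By repeating this replacement on suitable ovals, we can bring any two subbundles to the same degree and the same component of the Picard variety. ∎

### 5.3. Square integrability

Let $A,B$ be line bundles with $AB=KM$. For sections $a_1,\dots,a_j$ of $A$ and $b_1,\dots,b_j$ of $B$, put
$$\Theta(e)=\det\langle e,a_ib_l\rangle,\qquad\Theta(\partial)=\det(\partial_{a_ib_l}).$$
For a set $I$ of roots of $s$, let $\mathrm{Res}_I$ be the product of the $y_i-y_l$, over $i\in I$ and $l\notin I$ lying in the same coordinate disc.

**Lemma 5.3.1.** *Near any divisor, a function $F$ of the form (4) satisfies $\Theta(\partial)F=\sum_Ih_I/\mathrm{Res}_I$, where the $h_I$ are holomorphic in the ordered roots and the scale of $s$.*

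*Proof:* We first show that
$$\Theta(\partial)F=F\det(\partial_{a_ib_l}\log F).\tag{7}$$
Suppose that $F=\prod t_\alpha^{\mu_\alpha}$ with $t_\alpha=s(x_\alpha)$. Then $\partial_{ab}$ acts as $\sum a(x_\alpha)b(x_\alpha)\,\partial/\partial t_\alpha$. The Cauchy–Binet expansion of $\Theta(\partial)$ contains no repeated derivative, and (7) follows.

Now let $s$ be near a section $s_0$ with a simple zero $y_0$, and let $f(y_0)\ne0$. The nearby zero $y$ of $s$ satisfies
$$\log\frac{f(y)}{f(y_0)}=-\frac1{2\pi i}\oint\log(s/s_0)\,d\log f.$$
Using Riemann sums, we see that (4) is generically a locally uniform limit of constant multiples of functions of the previous kind. So (7) holds for it too.

The matrix in (7) is a sum of rank one matrices $c_y\,a_i(y)b_l(y)$, where $y$ runs over the roots and the $p_\alpha$. At a root, $c_y=-f'(y)/f(y)s'(y)$, where $f$ is the corresponding factor $f_i\,\omega^{1/2}$. Expand by Cauchy–Binet. In a term which involves the set $I$ of roots, both minors are divisible by the Vandermonde product $\Delta_I$. On the other hand, $\prod_{i\in I}s'(y_i)$ is a unit times $\Delta_I^2\,\mathrm{Res}_I$. The factor $F$ cancels the denominators $f(y)$. ∎

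Take now $A$ real of degree $m/2+g-1$. Then $A$ and $B$ both have $j=m/2$ independent sections. Let the $a_i$ and $b_l$ be real bases, chosen analytically in $M$.

**Lemma 5.3.2.** *The distribution $\Theta\Psi_m$ is a locally integrable function. For almost every $M$ it is square integrable on the unit sphere of $V_M^*$.*

*Proof:* Let $\varpi_*F$ be one of the terms of §5.1. By Lemma 5.3.1, any minor of $(\partial_{a_ib_l})$ sends $F$ to a function with at most simple poles on the diagonals. This function is symmetric in the roots of $r$, so it has no pole on the diagonals between them. It is therefore admissible.

By Laplace expansion, Lemma 5.1.1 and induction on the size of the minors,
$$\Theta(\partial)\varpi_*F=\varpi_*\Theta(\partial)F.$$
Off the zero section, $\Theta(\partial)W_m$ is thus a function, locally bounded by $C\sum_I|\mathrm{Res}_I|^{-1}$.

This function is in $L^p_{loc}$ for $1<p<2$. Indeed, in root coordinates Lebesgue measure has density $|\Delta_I\Delta_{I^c}\mathrm{Res}_I|$, and
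$$|\Delta_I\Delta_{I^c}|\,|\mathrm{Res}_I|^{1-p}\le C\,\Big|\frac{\Delta_I\Delta_{I^c}}{\mathrm{Res}_I}\Big|^{p-1}\le C'\sum_\sigma\prod_i|y_i-y_{\sigma(i)}|^{1-p}.$$
The last step expands the Cauchy–Vandermonde determinant in each disc, and $\sigma$ runs over partial matchings between $I$ and $I^c$. The linear forms in each product are independent. On any real form of $\mathbb C^d$, some choice of their real or imaginary parts is therefore independent. As $p-1<1$, the product is locally integrable.

The degree of $\Theta(\partial)W_m$ is $-n+j>-n$, so there is no additional term on the zero section. On functions of this degree, the Fourier transform multiplies spherical harmonics of degree $k$ by a constant times
$$i^k\,\frac{\Gamma\big((k+j)/2\big)}{\Gamma\big((k+n-j)/2\big)}=O(k^{-(g-1)/2})$$
[SW, Ch. IV, §4]. So it maps the Sobolev space $H^{-1/2}$ of the sphere to $L^2$. Finally, $L^p\subset H^{-1/2}$ for $p$ close to $2$, and Fubini's theorem concludes the proof. ∎

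**Proposition 5.3.3.** *The generalized half-density $\psi$ is a nonzero vector of $\mathcal H_0$. The equality $\Psi_m=\psi_m$ holds on the whole semistable locus.*

*Proof:* We have $\Theta(e)\ne0$ exactly when $H^0(E_e\otimes AM^{-1})=0$. By Raynaud's theorem [R], a semistable rank two bundle with Euler characteristic zero has no sections after a general twist of degree zero. Real twists are Zariski dense. So the real polynomials $\Theta$ have no common zero on the semistable locus.

By Lemma 5.3.2, $\Psi_m$ is a locally integrable function there, equal almost everywhere to $\psi_m$. For almost every $M$ it is locally square integrable on the semistable part $S_M$ of $V_M^*$.

Choose one such $M$ in each component of $\mathrm{Pic}^m(\mathbb R)$, and let $S$ be the union of the $S_M$. Every real semistable $E$ of even degree can be twisted so that its determinant is one of these $M$. It then has $H^1(E)=0$ and a nowhere vanishing real section. So $S\to\mathrm{Bun}$ is smooth and reaches all such $E$.

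By the Narasimhan–Seshadri theorem for real bundles [BHH], the stable real bundles of degree zero lie in a family of semistable real bundles with compact base. Hence some compact set $C_0\subset S$ meets every fibre over the even part of $\mathcal B$. Let $C_1$ be a compact neighbourhood of $C_0$. Then
$$\int_{\mathcal B}v\,|\psi|^2=\int_{C_1}|\psi_m|^2\,de<\infty,$$
where $v(E)$ is the volume of the part of the fibre over $E$ lying in $C_1$. This volume is taken for a smooth positive density on the relative tangent bundle of $S\to\mathrm{Bun}$.

For $E=E_e\in\mathcal B$, the fibre in question is the fibre over $e$ of the submersion $S\times_{\mathrm{Bun}}S\to S$. Integrating a cutoff function supported near the diagonal section bounds $v(E_e)$ below by a continuous positive function of $e\in C_0$. Thus $\psi\in\mathcal H_0$.

If $\psi$ were zero, Lemma 5.3.2 would give $\Theta(\partial)W_m=0$ for every $\Theta$. Take a divisor $2x_1+\dots+2x_j+D''$, with distinct real $x_i$, and with $D''$ reduced, nonreal, of degree $2g-2$, and $\beta(D'')\ne0$. Let $\tau_i$ be the local discriminants.

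By (B), $W_m$ has near this divisor a term $h\prod(-\tau_i)_+^{1/2}$, with $h$ analytic and nonzero. Its other terms involve fewer square roots. On $V_M$, the form $d\tau_i$ is a nonzero multiple of evaluation at $x_i$. So the coefficient of $\prod(-\tau_i)^{-1/2}$ in the expansion of $\Theta(\partial)W_m$ is a nonzero multiple of
$$\det a_l(x_i)\,\det b_l(x_i).$$
For general $A$, the bundles $A(-\sum x_i)$ and $B(-\sum x_i)$, of degree $g-1$, have no sections. The coefficient is then nonzero, which is a contradiction. ∎

### 5.4. The spectrum

**Theorem 5.4.1.** *Every balanced pair is the eigenvalue of a joint eigenvector, unique up to a scalar. These vectors form an orthogonal basis of $\mathcal H$.*

*Proof:* Let $\psi$ be the vector of Proposition 5.3.3, and let $D\in X^{(2)}$. Take coordinates $(e,b)$ on $V^*_{M(D)}$, with $b\in\ker r_D$. Let $h(M,e)$ be a test function supported over $\mathcal B$, and let $\chi(b)$ be a test function with $\chi(0)=1$.

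A subsheaf of colength two in a stable bundle of even degree is semistable. So $\Psi_{m+2}$ and $\psi_{m+2}$ agree on $h(M,e)\chi(\varepsilon b)$. Let $\varepsilon\to0$.

- By Lemma 4.1.1 and dominated convergence, the value of $\psi_{m+2}$ tends to $\langle(H_D\psi)_m,h\rangle$.
- The function $W_{m+2}$ is continuous off the origin, is $O(|s|^{1-g})$, and restricts to $\beta(D)W_m$ on $V_M$. So the value of $\Psi_{m+2}$ tends to $\beta(D)\langle\Psi_m,h\rangle$.

Hence $H_D\psi=\beta(D)\psi$ for all $D\in X^{(2)}$.

If $\varphi=0$, then $H_x^2\psi=0$, so $H_x\psi=0$ and $\psi$ is the required eigenvector. Otherwise choose $x_0$ with $\varphi(x_0)\ne0$, and put $\psi'=H_{x_0}\psi/\varphi(x_0)$. Then $H_x\psi'=\varphi(x)\psi$, and
$$H_x\psi=\frac{H_xH_{x_0}\psi'}{\varphi(x_0)}=\varphi(x)\psi'.$$
So $\psi+\psi'$ is the required eigenvector. Uniqueness is Proposition 4.2.1.

Distinct pairs give orthogonal vectors in a separable space, so there are only countably many balanced pairs. By Corollary 3.2.2 the joint spectral measure is carried by this countable set. The eigenvectors therefore span a dense subspace of $\mathcal H$. ∎

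**Corollary 5.4.2.** *The common kernel of the operators $H_x$, $x\in X(\mathbb R)$, has a basis indexed by the balanced pairs with $\varphi=0$. It is nonzero.*

*Proof:* The first assertion follows from the theorem. Write the complete hyperbolic metric of $X'$ as $4|dz|^2/\Phi_0^2$, with $\Phi_0>0$. Then $\Phi_0$ satisfies (L). By Schwarz reflection it equals $2|\mathrm{Im}\,z|$ in a suitable coordinate near each real point. So $(0,-\Phi_0)$ is balanced. ∎

### 5.5. Perspectives

Part (3) of [EFK1, Conjecture 1.2] asserts that the Hecke operators have zero common kernel. By Corollary 5.4.2 this fails over $\mathbb R$ if only real points are used, even on bundles which are split along every oval. It holds on $\mathcal H$ when all closed points are used, since (L) excludes $\Phi=0$.

The next case to consider is that of marked points. On $\mathbb P^1$ the eigenvalues have logarithmic singularities at real marked points [EFK2]. We expect the logarithmic gluing conditions of [HJ, §5.2.1] to govern them in every genus, but we have not proved this.

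## References

[AT] F. Ambrosino, J. Teschner, *Analytic Langlands correspondence from separation of variables*, arXiv:2510.06991.

[BHH] I. Biswas, J. Huisman, J. Hurtubise, *The moduli space of stable vector bundles over a real algebraic curve*, Math. Ann. 347 (2010).

[D] V. Drinfeld, *Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $GL(2)$*, Amer. J. Math. 105 (1983).

[DT] D. Dinh, J. Teschner, *Classical limit of the geometric Langlands correspondence for $SL(2,\mathbb C)$*, arXiv:2312.13393.

[EFK1] P. Etingof, E. Frenkel, D. Kazhdan, *Hecke operators and analytic Langlands correspondence for curves over local fields*, Duke Math. J. 172 (2023); arXiv:2103.01509.

[EFK2] P. Etingof, E. Frenkel, D. Kazhdan, *Analytic Langlands correspondence for $PGL_2$ on $\mathbb P^1$ with parabolic structures over local fields*, Geom. Funct. Anal. 32 (2022); arXiv:2106.05243.

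[EFK3] P. Etingof, E. Frenkel, D. Kazhdan, *A general framework for the analytic Langlands correspondence*, arXiv:2311.03743.

[F] E. Frenkel, *Affine algebras, Langlands duality and Bethe ansatz*, arXiv:q-alg/9506003.

[GH] B. Gross, J. Harris, *Real algebraic curves*, Ann. Sci. École Norm. Sup. 14 (1981).

[GW] D. Gaiotto, E. Witten, *Gauge theory and the analytic form of the geometric Langlands program*, arXiv:2107.01732.

[HJ] P. Harinck, N. Jacquet, *Distributions propres invariantes sur la paire symétrique $(\mathfrak{gl}(4,\mathbb R),\mathfrak{gl}(2,\mathbb R)\times\mathfrak{gl}(2,\mathbb R))$*, arXiv, February 2011.

[LN] H. Lange, M. S. Narasimhan, *Maximal subbundles of rank two vector bundles on curves*, Math. Ann. 266 (1983).

[R] M. Raynaud, *Sections des fibrés vectoriels sur une courbe*, Bull. Soc. Math. France 110 (1982).

[SW] E. Stein, G. Weiss, *Introduction to Fourier analysis on Euclidean spaces*, Princeton University Press, 1971.
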